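\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\epf}{\hfill$\blacksquare$\bigskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}

\title{Central binomial coefficients coprime to several primes:
Pomerance's condition up to a factor of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A heuristic of Pomerance predicts that $\binom{2n}{n}$ is infinitely often
coprime to distinct odd primes $p_1,\dots,p_r$ when
$\sum_j\log(2p_j/(p_j+1))/\log p_j<1$. We prove this whenever the sum is at
most $1/2$. In particular it holds for any $r$ primes exceeding $4^r$, and a
slightly sharper form covers any three primes exceeding $50$. Theorems of
Croot, Mousavi and Schmidt, and of Bloom and Croot, gave only divisibility to
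low multiplicity, and for much larger primes.
\end{abstract}

\section{Introduction}

A well-known problem of R. L. Graham asks whether $\binom{2n}{n}$ is coprime to
$105$ for infinitely many $n$. This is a question about digits, by the
following result \cite{kummer}.
\bigskip

\noindent{\bf Kummer's Theorem:}\ The exponent $\nu_p\bigl(\binom{2n}{n}\bigr)$
is the number of carries in the base-$p$ addition $n+n$.
\bigskip

\noindent Thus an odd prime $p$ fails to divide $\binom{2n}{n}$ exactly when all
base-$p$ digits of $n$ are at most $(p-1)/2$.

Erd\H os, Graham, Ruzsa and Straus \cite{egrs} settled the corresponding problem
for any two odd primes. For $r$ primes, Pomerance's heuristic \cite{pomerance}
treats the bases as independent. As explained in \cite{cms}, it predicts
infinitely many $n$ with $\binom{2n}{n}$ coprime to $p_1\cdots p_r$ when
\begin{equation}\label{condition}
-\sum_{j=1}^r\frac{\log\bigl(\frac12+\frac1{2p_j}\bigr)}{\log p_j}\ <\ 1,
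\end{equation}
and finitely many when the left side exceeds $1$. For primes of similar size the
threshold is near $2^r$.

Croot, Mousavi and Schmidt \cite{cms} proved that if $p_1,\dots,p_r\ge
c_0(r,\varepsilon)$, then infinitely many $n$ satisfy
$\nu_{p_j}\bigl(\binom{2n}{n}\bigr)\le\varepsilon\log n/\log p_j$ for all $j$.
Bloom and Croot \cite{bc} made the bound on the primes independent of
$\varepsilon$; for $r=3$ their bound is $10^{94}$. We make all the valuations
zero, in a range within a factor of two of (\ref{condition}).

\begin{theorem}\label{main}
For an odd prime $p$ put
$$\kappa(p)\ =\ 1-\frac{\log\lfloor (p+3)^2/16\rfloor}{2\log p}.$$
Let $p_1,\dots,p_r$ be distinct odd primes with $\kappa_0:=\sum_j\kappa(p_j)<1$.
Then
$$\#\Bigl\{n\le x:\ \gcd\Bigl(\binom{2n}{n},\,p_1\cdots p_r\Bigr)=1\Bigr\}\ \ge\
x^{1-\kappa_0-o(1)}\qquad(x\to\infty).$$
In particular there are infinitely many such $n$ whenever the left side of
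(\ref{condition}) is at most $1/2$.
\end{theorem}

The last assertion holds because
$16\lfloor(p+3)^2/16\rfloor\ge(p+1)(p+5)>(p+1)^4/p^2$. Since
$\kappa(p)<\log4/\log p$, any $r$ primes exceeding $4^r$ qualify. So do any three
primes exceeding $50$, since $\kappa(53)<0.336$ and $\kappa(p)<0.33$ for
$p\ge59$. We do not reach the whole range (\ref{condition}), and Graham's case
$3,5,7$ is not covered. The proof gives no effective bound for the $o(1)$.

We bound a Fourier expansion term by term, which is what costs the factor of
two. Yu \cite{yu1,yu2} related Graham's problem to projections of Cantor sets,
and studied those through $\ell^1$ norms of Fourier coefficients; see also
\cite{yy} for integers omitting digits in several large bases. The difficulty
is that the directions of projection are dictated by powers of the primes, and
cannot be taken to be generic. To control them we use the quantitative Subspace
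Theorem of Evertse and Ferretti \cite{ef}, Shmerkin's theorem on $L^q$
dimensions \cite{sh}, and the determinant method of Bombieri, Pila and Wilkie
\cite{bp,pw}. The last is applied to approximate solutions, as in Habegger
\cite{hab}. As in \cite{cms}, we must allow for rational relations among the
$1/\log p_j$, which Schanuel's conjecture would exclude.

\section{Proof of the Main Theorem}

The case $r=1$ is trivial, so let $r\ge2$. We write $e(x)=e^{2\pi ix}$, and
$\|x\|$ for the distance from $x$ to $\Z$. Let $g_j$ be a power of $p_j$. For
real $t$ put
$$\lambda_j=\log g_j,\qquad a_j(t)=\lfloor t/\lambda_j\rfloor,\qquad
u_j(t)=t-a_j(t)\lambda_j .$$
For vectors, $|m|=\max_j|m_j|$ and $m\cdot e^u=\sum_jm_je^{u_j}$.

Every integer has a unique {\it balanced} base-$g_j$ expansion, with digits
$|k|<g_j/2$. Give these digits weights $\omega_j(k)\in(0,1]$, with
$\omega_j(0)=1$, and put $\Omega_j=\sum_k\omega_j(k)$. For $m\in\Z^r$, expand
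each $m_j$ in balanced base $g_j$. Let $\omega(m)$ be the product of the weights
of all the digits, and $s(m)$ the number of nonzero digits.

\begin{theorem}\label{tech}
Suppose $\kappa:=\sum_j(\log\Omega_j)/\lambda_j<1$. Fix
$z,\delta,\varepsilon\in(0,1)$ and $B\ge1$. There is $\Delta_0$ such that, for
every $\rho>0$, some $u^*\in\prod_j[0,\lambda_j)$ has the following property.
For every $y\in\R^r$ and all large $X$ there is $T\in[X,(1+\delta)X]$ such that,
with $a_j=a_j(T)$:
\begin{enumerate}
\item[(i)] $|u(T)-u^*|\le\rho$.
\item[(ii)] $\sum z^{s(m)}\omega(m)\le\varepsilon$, where the sum is over all
$m$ with $|m|>e^{\Delta_0}$, $|m_j|<g_j^{a_j}/2$ and
$\|\sum_jm_jg_j^{-a_j}\|\le Be^{-T}$.
\item[(iii)] There are a real $x_0$ and positive integers $N_j$, divisible by
$g_j^{a_j+1}$ and with all ordinary base-$g_j$ digits in $\{0,(g_j-1)/2\}$, such
that $|(x_0-N_j)e^{-T}-y_j|\le\rho$ for all $j$. Moreover $N_je^{-T}$ is bounded
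independently of $X$.
\end{enumerate}
\end{theorem}

Part (ii) disposes of the large frequencies. Part (iii) supplies leading digits
which give the remaining frequencies any phases we like.
\bigskip

We deduce Theorem \ref{main}. Put $q_j=\lfloor(p_j+3)/4\rfloor$,
$q_j'=\lceil(p_j+3)/4\rceil$ and $g_j=p_j^E$. Let $\mu_j$ be the convolution of
the uniform measures on the integers in $[0,g_j)$ with all base-$p_j$ digits less
than $q_j$, respectively less than $q_j'$. All digits occurring in its support
are at most $(p_j-1)/2$. Put
$$\phi_j(\theta)=\sum_d\mu_j(d)e(-d\theta),\qquad
w_j(k)=\max_{|g_j\theta-k|\le1/2}|\phi_j(\theta)| .$$
Cauchy--Schwarz and Parseval give $\int_0^1|\phi_j|\le(q_jq_j')^{-E/2}$. By
Bernstein's inequality,
$$\sum_{|k|<g_j/2}w_j(k)\ \le\ g_j\int_0^1|\phi_j|+\int_0^1|\phi_j'|\ \le\
8g_j^{\kappa(p_j)} .$$
Since $\mu_j$ charges $0$ and $1$, there is $z\in[1/2,1)$ with $w_j(k)\le z$ for
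all nonzero digits $k$. For these put $\omega_j(k)=w_j(k)/z$. Then
$\Omega_j\le16g_j^{\kappa(p_j)}$, and we fix $E$ so large that $\kappa<1$.

Let $W(n)$ be $\prod_jg_j^{a_j}$ times the product, over $j$, of the
$\mu_j$-masses of the last $a_j$ ordinary base-$g_j$ digits of $n$. Then
$0\le W\le e^{\kappa_0T}$, and
$$W(n)=\sum_{|m_j|<g_j^{a_j}/2}c_T(m)\,e\Bigl(n\sum_j\frac{m_j}{g_j^{a_j}}\Bigr),
\qquad c_T(m)=\prod_j\prod_{i=1}^{a_j}\phi_j(m_j/g_j^i).$$
Modulo $1$, the number $m_j/g_j^i$ is within $1/(2g_j)$ of $k/g_j$, where $k$ is
the $i$th balanced digit of $m_j$. Hence $|c_T(m)|\le z^{s(m)}\omega(m)$. For
fixed $m$, $c_T(m)$ has a limit $c(m)$ as $T\to\infty$.

Fix a real $\psi\le1_{[0,1]}$ with $\psi(x)\ll x^{-2}$, $\widehat\psi(0)>0$ and
$\widehat\psi$ compactly supported. For example take
$\psi(x)=(1-t^2)(\sin(Rt)/Rt)^4$, with $t=2x-1$ and $R$ large. Put
$\gamma=1/(2\max g_j)$, and choose $B$ so that $\widehat\psi$ vanishes outside
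$[-\gamma B,\gamma B]$. Apply Theorem \ref{tech} with
$\varepsilon=\widehat\psi(0)/(4\|\widehat\psi\|_\infty)$. By Poisson summation
and (ii), for any real $x_0$,
\begin{equation}\label{poisson}
\frac1{\gamma e^T}\sum_n\psi\Bigl(\frac{n-x_0}{\gamma e^T}\Bigr)W(n)\ \ge\
\Phi\bigl(u(T),(x_0g_j^{-a_j})_j\bigr)-\frac{\widehat\psi(0)}4-o(1),
\end{equation}
where
$$\Phi(u,\theta)=\sum_{|m|\le e^{\Delta_0}}c(m)\,e(m\cdot\theta)\,
\widehat\psi(-\gamma\,m\cdot e^u).$$
This function is real and continuous, and does not depend on $\rho$. It is
$\Z^r$-periodic in $\theta$, with mean $\widehat\psi(0)$. Take $\rho$ small,
choose $\theta\in[1/4,5/4]^r$ with $\Phi(u^*,\theta)\ge\widehat\psi(0)$, and put
$y_j=\theta_je^{-u_j^*}$. By (i) and (iii),
$(x_0-N_j)g_j^{-a_j}=\theta_j+O(\rho)$. So the right side of (\ref{poisson})
exceeds $\widehat\psi(0)/2$.

Consequently $\gg e^{(1-\kappa_0)T}$ integers $n\in[x_0,x_0+\gamma e^T]$ have
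$W(n)>0$. Each satisfies $0<n-N_j<2g_j^{a_j}$. Its base-$p_j$ expansion therefore
consists of digits of $N_j$, then a digit $0$ or $1$, then digits allowed by
$\mu_j$. All are at most $(p_j-1)/2$. Since $n\ll e^T$ and $\delta$ is arbitrary,
Theorem \ref{main} follows.

\section{Proof of Theorem \ref{tech}}

Implied constants may depend on the $g_j$, the $\omega_j$ and $B$.

\subsection{Words and relations}

A {\it position} is a pair $(j,a)$ with $a\in\Z$, and its {\it time} is
$a\lambda_j$. A {\it word} $k$ assigns a balanced digit $k_{j,a}$ to every
position, with finitely many nonzero. We define $\omega(k)$ and $s(k)$ as before.
When we count or locate digits we always mean nonzero ones. A word is {\it on} an
interval if the times of its digits lie there, and $k_{\le b}$ is its
restriction to times at most $b$. The {\it weight} of a set of words is
$\sum\omega(k)$. Put
$$\xi_j(k)=\sum_ak_{j,a}g_j^{-a},\qquad\xi=\sum_j\xi_j,\qquad
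\tau(b)=2B\sum_jg_j^{-a_j(b)}\asymp e^{-b}.$$

A {\it relation} is a nonzero digitwise difference of two words. It {\it starts}
at the time of its earliest digit. A word {\it follows $y\in\R$ until $b$} if
$|y+\xi(k_{\le b})|\le\tau(b)$. A relation {\it lasts until $b$} if
$|\xi(k_{\le b})|\le2\tau(b)$. Summing geometric series shows that both
properties persist when $b$ is decreased. The difference of two distinct words
following $y$ until $b$ lasts until $b$.

Suppose a relation starts at $t$, and has no digit in some subinterval of
$(t,t']$ of length $\max\lambda_j$. Then
\begin{equation}\label{lead}
\max_j|\xi_j(k)|\ \gg\ e^{-t'} .
\end{equation}
Indeed, in the base of the first digit, the part before an empty position
$(j,a)$ is a nonzero multiple of $g_j^{1-a}$, and the part after it has size at
most $g_j^{-a}$.

Words on $(-\infty,T]$ correspond to vectors $m\in\Z^r$ by
$m_j=g_j^{a_j(T)}\xi_j(k)$. Then $e^T\xi(k)=m\cdot e^{u(T)}$, and $k$ starts at
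$T-\log|m|+O(1)$. Let $Z_n(T,\Delta)$ be the supremum over $y$ of the weight of
the words on $(T-\Delta,T]$ with $s(k)\le n$ that follow $y$ until $T$. The
correspondence shows that
\begin{equation}\label{stable}
Z_n(T,\Delta)\ll Z_n(T',\Delta)\qquad\mbox{if }|u(T)-u(T')|\le e^{-\Delta}.
\end{equation}

Let $\TT$ be the closure of $u(\R)$ in $\prod_j\R/\lambda_j\Z$. It is a torus, in
which $u(t)$ equidistributes uniformly on long intervals. The ratios
$\lambda_j/\lambda_{j'}$ are irrational, so $\TT$ projects onto every product of
two factors. Hence its tangent space contains a vector $\alpha$ with distinct
coordinates.

\subsection{Thin relations start at few times}

Let $A\ge10$ be an integer, and put
$$R=r!(2A)^r,\qquad M=9R^3,\qquad K=100rM .$$

\begin{lemma}\label{sunit}
Let $(n_{\nu j})$ be an integer matrix with at most $R$ rows, $r$ columns, and
entries of size at most $H$, where $H\ge2$. Split its rows into two groups, and
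suppose that in some column the entries from different groups differ by at least
$M$. For all but $O_A(H^4)$ powers $\sigma$ of $K$ the following holds. If
$$x_\nu=c_\nu\prod_jg_j^{a_{\nu j}},\qquad c_\nu,a_{\nu j}\in\Z,\quad
|c_\nu|\le e^{2r\sigma},\quad|a_{\nu j}\lambda_j-n_{\nu j}\sigma|\le\sigma,$$
and $X,Y$ are the sums of the $x_\nu$ over the two groups, then
$|X+Y|\ge e^{-M\sigma}|X|$.
\end{lemma}

\pf Let $S=\{\infty,p_1,\dots,p_r\}$. We use \cite[Theorem 1.1]{ef} in the
following form. For $v\in S$ let $L_{1v},\dots,L_{nv}$ be independent forms taken
from $X_1,\dots,X_n$, $X_1+\dots+X_n$. Let $\gamma_{\nu v}$ be reals of size at
most $H'$, where $H'\ge2$, with total at most $-n$. Then the $S$-integral points
that satisfy all the inequalities $|L_{\nu v}(x)|_v\le e^{\gamma_{\nu v}\sigma}$,
for some $\sigma\ge\log n$, lie in $O_n(H'^3\log^2H')$ proper subspaces. (In the
notation there, take $\delta=1/(2|S|H')$, $Q=e^{\sigma/\delta}$ and
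$c_{\nu v}=\delta(\gamma_{\nu v}-n^{-1}\sum_\mu\gamma_{\mu v})$.)

Call a family $(y_\nu)$, indexed by some of the rows, {\it admissible} if it has
the form in the lemma but with $0<|c_\nu|\le e^{3R^2\sigma}$. We claim that, for
all but $O_A(H^4)$ powers $\sigma$, every admissible family satisfies either
\begin{equation}\label{nocancel}
\Bigl|\sum y_\nu\Bigr|_v\ \ge\ e^{-5R^3\sigma}\max_\nu|y_\nu|_v\qquad(v\in S),
\end{equation}
or a nontrivial linear equation with integer coefficients of size at most
$e^\sigma$.

If (\ref{nocancel}) fails at $v$, take the coordinate forms, but at $v$ replace
the largest coordinate by the sum. Take
$\gamma_{\nu\infty}=\sum_jn_{\nu j}+r+3R^2$ and $\gamma_{\nu p_j}=1-n_{\nu j}$,
and subtract $5R^3$ for the replaced form. This puts the failing families in
$O_A(H^3\log^2H)$ proper subspaces. Within one subspace, the span of the failing
families with parameter at most $\sigma$ increases at most $R$ times. If it last
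increased at $\sigma'$, it satisfies an equation with integer coefficients
$e^{O_A(H\sigma')}$. This is at most $e^\sigma$, except for $O_A(\log H)$ powers
$\sigma$ after each increase. The claim follows.

Now discard zero terms, and suppose (\ref{nocancel}) fails for $(x_\nu)$. The
claim gives a vanishing sum of multiples of some of the terms. If deleting one
term of that sum leaves a family violating (\ref{nocancel}), the claim gives a
shorter vanishing sum. So we reach a vanishing sum, with multipliers at most
$e^{R\sigma}$, whose terms have the same $v$-adic size up to a factor
$e^{5R^3\sigma}$ for every $v\in S$. By the column hypothesis its terms lie in one
group.

Use this sum to eliminate one term. That multiplies $X$ and $Y$ by the same
nonzero integer, and the bound on the $c_\nu$ by at most $2e^{R\sigma}$. After at
most $R$ eliminations either no term is left or (\ref{nocancel}) holds, and all
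families used are admissible. Taking $v=\infty$ proves the lemma.\epf

An {\it $h$-pattern} is a matrix as in Lemma \ref{sunit} whose entries are each
within $K$ of one of $r$ integers of size at most $2K^{h+4}$. There are
$O_A(K^{rh})$ of them. Let $h_i$ be the least integer $h\ge0$ such that either
$h\ge i/2$, or $\sigma=K^{i-h-1}$ is exceptional for some $h$-pattern and some
splitting. Then $\#\{i\ge0:h_i\le h\}\ll_AK^{(r+4)h}$. So $h_i\to\infty$, and we
can fix a large $i_0=i_0(A)$ with
\begin{equation}\label{summable}
\sum_{i\ge i_0}K^{-(r+5)h_i}\ \le\ 1/2 .
\end{equation}

A {\it cell of level $i$} is an interval $(\nu K^i,(\nu+1)K^i]$ with $\nu\in\Z$.
A relation starting at $t$ is {\it thin at level $i$} if its digits in
$[t,t+K^i]$ lie in at most $2A$ cells of level $i-1$. It is {\it open at level
$i$} if it fails to be thin at fewer than $h_i/r$ of the levels in $(i-h_i,i]$.

\begin{lemma}\label{starts}
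Let $i_0\le i'\le i$. Consider the relations that start at a time $t$ in a given
interval of length $K^{i+3}$, last until $t+K^i$, and are open at every level in
$[i',i]$. Their starts are covered by $2^r$ intervals of length $2K^{i'+1}$. The
same holds with ``thin'' in place of ``open''.
\end{lemma}

\pf Otherwise $2^r$ starts are pairwise more than $K^{i'+1}$ apart. Bisect their
convex hull, keep the more populous half, set aside the opposite endpoint, and
repeat. In reverse order, this gives relations $k_1,\dots,k_r$ with starts
$t_1,\dots,t_r$ such that $t_q$ is at least $d_q/2$ from each of
$t_1,\dots,t_{q-1}$, where $d_q={\rm diam}\{t_1,\dots,t_q\}$.

For $q\ge2$ choose nondecreasing $i_q\in[i',i]$ with
$K^{i_q+1}<d_q\le K^{i_q+3}$. All $r$ relations are thin at some common level in
$(i_q-h_{i_q},i_q]$. Take the largest such level, let $D_q$ be the length of its
cells, and put $\sigma_q=D_q/K$. These numbers are nondecreasing. Put
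$\sigma_1=\sigma_2$.

The vectors $x_q=e^{t_q}(\xi_j(k_q))_j$ are bounded, and their coordinate sums
are $O(e^{-K^i})$. By (\ref{lead}), $|x_q|\ge e^{-3A\sigma_q}$. We show by
induction that
\begin{equation}\label{wedge}
|x_1\wedge\dots\wedge x_q|\ \ge\ e^{-2qM\sigma_q}.
\end{equation}
The right side is at least $e^{-K^i/50}$. So (\ref{wedge}) implies that every
unit vector in the span of $x_1,\dots,x_q$ has coordinate sum of size at most
$1/2$. For $q=r$ this is absurd, and the lemma will follow.

Assume (\ref{wedge}) for $q-1$, and let $j$ index a largest coordinate of $x_q$.
The $j$th basis vector has distance $\gg1$ from the span of
$x_1,\dots,x_{q-1}$. So these vectors have a minor of size
$\gg e^{-2(q-1)M\sigma_q}$ on some set of columns $J\not\ni j$.

Truncate each $k_l$ at time $t_l+D_q$, which changes $x_l$ by $O(e^{-D_q})$. Split
each entry according to the cells of length $\sigma_q$, and expand the minor of
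$x_1,\dots,x_q$ on $J\cup\{j\}$. The base-$g_l$ digits in a cell ending at $b$
contribute $g_l^{-a_l(b)}$ times an integer $O(e^{\sigma_q})$. Measure exponents
from the cell of $t_1$. Up to a common factor, we get at most $R$ terms as in
Lemma \ref{sunit}, with an $h$-pattern, where $D_q=K^{i_q-h}$ and $h<h_{i_q}$.

Let $X$ be the sum of the terms that take column $j$ from row $q$. The column
hypothesis holds since $d_q>KD_q$. Also $X$ is, up to sign, the product of the
chosen entry and the chosen minor, both truncated. Lemma \ref{sunit} now gives
(\ref{wedge}).\epf

Call $T$ {\it good at level $i$} if no relation that is open at level $i$ starts
at a time $t\in[T-2K^{i+1},T]$ and lasts until $t+K^i$. Let $i\ge i_0$. By Lemma
\ref{starts}, within a cell of level $i+2$, all but at most $6\cdot2^r\le K/2$
cells of level $i+1$ consist of times that are good at level $i$.

\subsection{Two propositions and their consequences}

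\begin{proposition}\label{propa}
There is $C$ with the following property. Let $d,L\ge2$ and $0\ne c\in\R^r$. In
any interval of length $L$, the $t$ with $|c\cdot e^{u(t)}|\le L^{-d^C}|c|$ are
covered by $d^CL^{1/d}$ unit intervals.
\end{proposition}

\begin{proposition}\label{propb}
Let $\eta>0$, let $A$ be large in terms of $\eta$, and let $M_0\ge1$. Suppose
$1\le\Delta\le\Delta'$, and that $T$ is good at every level $i\ge i_0$ with
$M_0\Delta\le K^i\le\Delta'/M_0$. Then for all $n$,
$$Z_n(T,\Delta')\ \ll_{\eta,A,M_0}\ e^{\eta n}Z_n(T,\Delta).$$
\end{proposition}

\noindent{\bf Remark:} When $\Delta'/\Delta$ is bounded, Proposition \ref{propb}
needs no hypothesis on $T$.
\bigskip

We first draw two consequences from Proposition \ref{propa} alone. Call $t$
{\it $(D,s)$-resonant} if some relation on $(-\infty,t]$ with at most $s$ digits
starts in $[t-D-1,t-D]$ and lasts until $t$. The corresponding vector $m$ has
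$|m|\ge e^{D-O(s)}$ by (\ref{lead}), and $m\cdot e^{u(t)}\ll1$. Suppose
$D\ge2d^C\log L$, $s\ge1$, and $s/D$ is below a small constant. Counting the
possible $m$, we find that the $(D,s)$-resonant times in an interval of length
$L$ are covered by
\begin{equation}\label{resonant}
\exp\bigl(O(s\log(D/s))\bigr)\,d^CL^{1/d}
\end{equation}
unit intervals.

\begin{lemma}\label{dense}
$Z_\infty(T,\Delta)\le e^{o(\Delta)}$ as $\Delta\to\infty$, uniformly in $T$.
\end{lemma}

\pf We use \cite[Theorem 1.11]{sh}. Let $F$ be a uniquely ergodic continuous map
of a compact metric space, and let $t_0>0$. Let $P_u$ be probability measures on
a fixed compact interval, with boundedly many atoms. Let $\mu_u$ be the
convolution over $n\ge0$ of the dilates of $P_{F^nu}$ by $e^{-nt_0}$. Suppose the
$\mu_u$ are non-atomic, and that $P_u$ and $\mu_u$ are continuous at almost every
$u$. Suppose also that, for almost every $u$ and infinitely many $n$, the sums of
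atoms of the first $n$ factors are distinct and $e^{-O_u(n)}$-separated. Then,
for $q>1$ and uniformly in $u$,
$$\frac{\log\sum_J\mu_u(J)^q}{(q-1)\log\rho}\ \longrightarrow\
\min\Bigl(1,\ \frac{-\int\log\|P_u\|_q^q\,du}{(q-1)t_0}\Bigr),$$
where $J$ runs over the dyadic intervals of length $\rho\to0$.

Let $F$ be translation by $u(t_0)$ on $\TT$, with $t_0<1$ chosen to make it
uniquely ergodic. Let $P_u$ be the law of $\sum k_je^{u_j-\lambda_j}$, summed over
the $j$ with $\lambda_j-u_j\le t_0$, where the $k_j$ are independent with laws
$\omega_j/\Omega_j$. Then $\mu_{u(t)}$ is the law of $e^t\xi(k)$ when all digits
after time $t$ are chosen independently in this way. Non-atomicity and almost
everywhere continuity are clear.

By Proposition \ref{propa} with $d=2$, for $m\ne0$ the set of $u\in\TT$ with
$|m\cdot e^u|<L^{-2^C}|m|$ has measure $O(L^{-1/2})$. There are $e^{O(n)}$
differences of sums of atoms at stage $n$, so the Borel--Cantelli lemma gives the
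separation.

Since $\|\omega_j/\Omega_j\|_q^q\le\Omega_j^{1-q}$ and $\kappa<1$, the limit is at
least $\kappa$ for every $q$. So intervals of length $O(e^{-\Delta})$ have
$\mu_u$-measure at most $e^{-(\kappa-o(1))\Delta}$. The set of all words on
$(T-\Delta,T]$ has weight $\asymp e^{\kappa\Delta}$, and the lemma follows.\epf

\subsection{Completion of the proof of Theorem \ref{tech}}

Fix $\eta>0$ with $ze^{6r\eta}<1$, and fix $A$ as in Proposition \ref{propb}. We
may assume $\delta\le1/2$.

\begin{lemma}\label{extend}
There is $C_1\ge2r$ with the following property. Let $\mathcal B\subset\TT$ be a
ball of radius $e^{-\Delta}$, $\Delta\ge1$, and suppose $Z_n(T,\Delta)\le F_n$ for
all $n$ whenever $u(T)\in\mathcal B$. Let $n_0\ge1$. For every real $X$ with $|X|$
large there is $T\in[X,X+\delta|X|]$ such that $u(T)$ lies in the concentric ball
$\frac12\mathcal B$, $Z_n(T,|T|)\le C_1e^{2\eta n}F_n$ for all $n$, and
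$$|m\cdot e^{u(T)}|>2B\quad\mbox{if }s(m)\le n_0\mbox{ and }
C_1\max(\Delta,n_0)\le\log|m|\le|T|/C_1 .$$
\end{lemma}

\pf Take $i_1$ large in terms of $\Delta$ and $n_0$, and put
$\Delta_1=K^{i_1+1}$. Start from a cell of level $I$ inside $[X,X+\delta|X|]$,
with $K^I\asymp|X|$. From a cell of level $i+2$, pass to a uniformly random
subcell of level $i+1$ consisting of times good at level $i$. On reaching level
$i_1+1$, choose $T$ uniformly in the cell. Then $T$ is good at the levels
$i_1,\dots,I-2$. Given its cell of any length $L=K^i\le K^I$, its density is at
most $(2/K)^i\le L^{-3/4}$.

By equidistribution, $u(T)\in\frac12\mathcal B$ with probability
$\gg e^{-r\Delta}$. Now use (\ref{resonant}) with $d=2$, $\log L\asymp D$ and
$s=\varepsilon_0D$, for a small constant $\varepsilon_0$. It shows that $T$ is
$(D,\varepsilon_0D)$-resonant with probability $\ll e^{-cD}$, for $D\le\Delta_1$
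and $|X|$ large. These constants do not depend on $i_1$. So we can choose $T$
with $u(T)\in\frac12\mathcal B$ that is not $(D,\varepsilon_0D)$-resonant for any
integer $D\in[C_2\Delta,\Delta_1]$, where $C_2$ is a constant.

Any two words on $(T-\Delta_1,T]$ with at most $n$ digits that follow the same $y$
until $T$ then agree up to time $T-\max(C_2\Delta,2n/\varepsilon_0)-2$. Hence
$Z_n(T,\Delta_1)\ll e^{\eta n}F_n$. This follows from Proposition \ref{propb} if
the maximum is $C_2\Delta$, and from Lemma \ref{dense} otherwise. Proposition
\ref{propb} then bounds $Z_n(T,|T|)$.

Finally, a vector $m$ violating the last assertion gives a relation with at most
$n_0$ digits that lasts until $T$. By non-resonance it starts before
$T-\Delta_1$. It fails to be thin at no more than $n_0$ levels, so it is open at
every level $i\ge i_1$. This contradicts goodness.\epf

We also use the theorems of Evertse \cite[Theorems 1 and 2]{ev} on sums of a
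bounded number of nonzero integers composed of a fixed finite set of primes. Up
to scaling, only finitely many such sums vanish without a vanishing proper
subsum. A sum with no vanishing subsum has size $\gg_\epsilon H^{1-\epsilon}$ for
every $\epsilon>0$, where $H$ is the size of its largest term.
\bigskip

\noindent{\bf Shrinking a ball.} Apply Lemma \ref{extend} with $X$ negative, and
write $T=-D$. Here $D$ is as large as we please. Let $\mathcal B'$ be any ball of
radius $e^{-2D}$ lying within $e^{-D/r}$ of $u(-D)$. Then
$\mathcal B'\subset\mathcal B$. All our balls will lie inside the open box
$\prod_j(0,\lambda_j)$. By (\ref{stable}) at length $D/r$ and Proposition
\ref{propb},
\begin{equation}\label{iterate}
Z_n(T',2D)\ll e^{3\eta n}F_n\qquad\mbox{whenever }u(T')\in\mathcal B' .
\end{equation}
We claim also that, for $u\in\mathcal B'$ and $s(m)\le n_0$,
\begin{equation}\label{free}
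|m\cdot e^u|>B\qquad\mbox{if }C_1\max(\Delta,n_0)\le\log|m|\le2C_1D .
\end{equation}
For $\log|m|\le D/C_1$ this follows from Lemma \ref{extend}. In the remaining
range, $e^Dm\cdot e^{u(-D)}$ is a sum of at most $n_0$ terms $kg_j^a$ with
$a\lambda_j\ge D$. A minimal vanishing subsum would involve two bases, and so two
terms whose ratio has height $\gg e^D$. For large $D$ there is none. Therefore
$|m\cdot e^{u(-D)}|\ge|m|e^{-o(D)}$, and (\ref{free}) follows.
\bigskip

\noindent{\bf Proof of (i) and (ii).} Start with a fixed ball inside the open box,
of radius $e^{-\Delta}$, for which $F_n=O(1)$. Shrink it $2r-1$ times. Then apply
Lemma \ref{extend} with the given large positive $X$. By (\ref{iterate}), the
resulting $T$ satisfies
$$Z_n(T,T)\le C_3e^{6r\eta n},$$
where $C_3$ depends neither on $n_0$ nor on the choices made in shrinking. Fix
$n_0$ with $(2r+1)C_3\sum_{n>n_0}(ze^{6r\eta})^n\le\varepsilon$, and put
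$\Delta_0=C_1\max(\Delta,n_0)$.

Every $m$ in (ii) is a word on $(0,T]$ following an integer of $[-r,r]$ until
$T$. So those with $s(m)>n_0$ contribute at most $\varepsilon$. There are none
with $s(m)\le n_0$. For $\log|m|\le T/C_1$ this follows from the successive ranges
in (\ref{free}) and from Lemma \ref{extend}. For larger $m$, consider the terms of
$\xi(k)$ together with minus the nearest integer, if that is nonzero. They have no
vanishing subsum, as their denominators show. So
$\|\xi(k)\|\ge|m|e^{-T-o(T)}>Be^{-T}$. This proves (ii).

For (i), make the ball produced by the first shrinking have radius at most
$\rho$, and let $u^*$ be its centre.
\bigskip

\noindent{\bf Proof of (iii).} We now specify the other $2r-2$ shrinkings, given
$y$. Let $V_l$ be the span of the coordinatewise powers
$\alpha^0,\dots,\alpha^l$, so that $V_{r-1}=\R^r$. Given $1\le l<r$ and $c>0$, we
may centre $\mathcal B'$ at $u(-D)-\beta\alpha$, where
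$\beta=(l!\,ce^{-D})^{1/l}$. If $u(T)\in\mathcal B'$, there are integers $b_j$ with
$b_j\lambda_j=T+D+\beta\alpha_j+O(e^{-2D})$. By Taylor's formula,
$$(g_j^{b_j}e^{-T})_j\ \in\ c\alpha^l+V_{l-1}+o(1)\qquad(D\to\infty).$$
Up to $o(1)$, this vector is the same for all such $T$.

Write $b_j^{(\nu)}$, $1\le\nu\le2r-2$, for the successive exponents, and put
$$N_j=\frac12\sum_{\nu=1}^{2r-2}(-1)^\nu g_j^{b_j^{(\nu)}} .$$
Use two consecutive shrinkings for each of $l=r-1,r-2,\dots,1$. They enter with
opposite signs. So their two values of $c$ can be chosen to make the coefficient
of $\alpha^l$ in $(N_je^{-T})_j$ match that in $-y$, and the higher coefficients
change by as little as we please. Thus $(N_je^{-T})_j$ is within $\rho$ of
$-y+V_0$, which provides $x_0$.

We have $a_j<b_j^{(1)}<b_j^{(2)}<\cdots$, and $(g^{b'}-g^b)/2$ is a block of
digits $(g-1)/2$. So the $N_j$ have the required form. This proves Theorem
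\ref{tech}, given the two propositions.

\subsection{Proof of Proposition \ref{propa}}

We use two results on sets in boundedly many variables.
\begin{itemize}
\item A semialgebraic subset of a bounded box, of dimension $w$ and complexity
$\beta$, is a union of $\beta^{O(1)}$ images of $(0,1)^w$ under semialgebraic maps
of complexity $\beta^{O(1)}$ with bounded first derivatives
\cite[Theorem 1]{bn}. We call these maps $C^1$ charts.
\item Consider a set defined by a first-order formula of bounded length from such
sets and the exponential function on a bounded interval. It has $\beta^{O(1)}$
components. If it lies in a bounded box and has dimension $w$, it lies within
$\eta$ of a union of $(\beta k\log(2/\eta))^{O(1)}$ images of $(0,1)^w$ under maps
whose derivatives up to order $k$ are $O(1)$ \cite[Lemma 2 and \S\S2--3]{bnz}.
\end{itemize}

\begin{lemma}\label{arc}
Let $\beta\ge2$ and $0<\eta\le1/2$. Let $f_j,v_j$ be at most $r$ pairs of
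semialgebraic functions of complexity $\beta$ on an interval of length $\eta$.
Suppose $v_j=O(1)$, and $|v_j'-v_l'|\ge\eta$ for $j\ne l$. If
$|\sum f_je^{v_j}|<\epsilon\max|f_j|$ throughout the interval, then
$\epsilon\ge\eta^{\beta^{O(1)}}$.
\end{lemma}

\pf We induct on the number of terms, the case of one term being clear. Below,
``subinterval'' means one of length at least $\eta\beta^{-O(1)}$. Suppose
$\epsilon<\eta^{\beta^C}$ with $C$ large. Passing to a subinterval and dividing,
we may assume that all the functions are smooth, that $|f_j|\le1$, and that
$$F=1+\sum_{j\ge2}f_je^{v_j}\ll\epsilon .$$
The function $F$ has $\beta^{O(1)}$ intervals of monotonicity, so
$|F'|\le\beta^{O(1)}\epsilon/\eta$ on a subinterval. By the induction hypothesis
applied to $F'$, all $|f_j'+f_jv_j'|$ are at most $\sqrt\epsilon$ on a further
subinterval. There, for some $j$ and some constant $\gamma$ with
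$|\gamma|\asymp1$, we have $f_j=\gamma e^{-v_j}+O(\sqrt\epsilon)$.

The functions $v_j$ and $f_j/\gamma$ satisfy a polynomial equation $P=0$ of degree
$\beta^{O(1)}$, whose largest coefficient we take to be $1$. So $G(x)=P(x,e^{-x})$
has size at most $\exp(\beta^{O(1)})\sqrt\epsilon$ on an interval of length
$\eta^2\beta^{-O(1)}$.

Now $G$ lies in the span of $N=\beta^{O(1)}$ functions $x^ae^{-bx}$, with
$0\le a,b\le\deg P$. Their Wronskian matrix at $0$ is a nonsingular integer matrix
with entries at most $\exp(\beta^{O(1)})$. Hence at any bounded point one of the
first $N$ Taylor coefficients of $G$ has size at least $\exp(-\beta^{O(1)})$.
Taylor's formula gives $\max|G|\ge\exp(-\beta^{O(1)})\rho^{N-1}$ on an interval of
suitably small length $\rho=\eta^{\beta^{O(1)}}$. This is a contradiction.\epf

For the proposition we may take $d$ integral and $|c|=1$. Translate the vectors
$a=a(t)$ by a fixed integer vector so that $|a|\ll L$. Each $a$ accounts for a
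bounded interval of $t$. The bounded quantities $v_j=u_j-u_1$ are affine functions
of $a$, and we use the coordinates $(a_1/L,v_2,\dots,v_r)$ in a bounded box. Put
$f=\sum c_je^{v_j}$.

We prove the following by induction on $w$. A semialgebraic subset $V$ of the box,
of dimension $w$ and complexity $d^{O(1)}$, contains at most
$(d\log2L)^{O(1)}L^{rw/d}$ points with $a\in\Z^r$ and $|f|\le\epsilon$, for a
suitable $\epsilon=L^{-d^{O(1)}}$. The case $w=r$, with $d$ replaced by $2r^2d$,
gives the proposition. The case $w=0$ is clear.

By cell decomposition we may assume that some $w$ of the $a_j$ are jointly
injective on $V$. We work in one $C^1$ chart of $V$. For a large integer constant
$C_4$, put
$$D=(C_4d)^r,\qquad k=C_4dD,\qquad\eta=L^{-2C_4D}.$$

First consider the set where $|\nabla(v_j-v_l)|\le\eta$ for a given pair $j\ne l$.
Cover it by $C^1$ charts. On each, $v_j-v_l$ varies by $O(\eta)$. Baker's theorem
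\cite{baker} gives $|b\lambda_j-b'\lambda_l|\ge L^{-O(1)}$ for integers $b,b'\ll L$
not both zero. So each of these charts contains $O(1)$ integer points.

Let $Y$ be the part of $(0,1)^w$ where $|f|\le\epsilon$ and all these gradients
exceed $\eta$. We claim that $Y$ contains no ball of radius $\eta$. Otherwise, one
of a fixed finite set of directions makes all the derivatives of the $v_j-v_l$ of
size $\gg\eta$ on a positive proportion of the ball. By Fubini's theorem this
holds on a segment in that direction of length $\eta d^{-O(1)}$. For suitable
$\epsilon$, that contradicts Lemma \ref{arc}.

So $Y$ lies within $\eta$ of its boundary, which has dimension less than $w$. The
chart is Lipschitz and extends to the closed cube. Hence the image of $Y$ lies
within $O(\eta)$ of $(d\log2L)^{O(1)}$ images of $(0,1)^{w-1}$ under maps with
bounded derivatives up to order $k$. Cut their domains into cubes whose side is a
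small constant times $L^{-1/d}$.

Consider the $N=\binom{D+w}{w}$ monomials of degree at most $D$ in the chosen
$a_j$. At the points belonging to one cube, Taylor's formula writes each monomial
as a polynomial of degree less than $k$ in $w-1$ variables, with error
$L^{O(D)-C_4D}$. Those polynomials form a space of dimension at most
$k^{w-1}\le N/2$. So the determinant of the monomials at any $N$ of these integer
points has size at most
$$N!\,L^{O(DN)-C_4DN/2}<1,$$
and therefore vanishes. Thus the points lie on a hypersurface of degree at most
$D$ in the chosen coordinates. It meets $V$ in dimension less than $w$, and the
induction hypothesis completes the proof.

\subsection{Proof of Proposition \ref{propb}}

We first confine the times at which words can branch. We then count words with a
given support, and finally let the support vary.

\subsubsection{Containers for the branching times}

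The next lemma is in the spirit of the container method of Kleitman and Winston
\cite{kw}. Given a set of times, call a cell of level $i$ {\it crowded} if the set
meets more than $A$ cells of level $i-1$ within that cell and the next. Suppose
the set meets $n$ cells of some level. Then at most $5n/A$ cells of higher levels
are crowded, because a forest with $n$ leaves has at most $n/(A/2-1)$ vertices
with more than $A/2$ children.

\begin{lemma}\label{containers}
Under the hypotheses of Proposition \ref{propb}, there are $\ell=\ell(A)$ and
$C=C(A,M_0)$ with the following property. The words on $(T-\Delta',T]$ with
$s(k)\le n$ that follow a given $y$ until $T$ split into at most $Ce^{\eta n}$
classes. Each class has a list of at most $\eta n+C$ intervals of length $\ell$.
If two of its members first differ at a time $t\le T-\Delta$, then $t$ lies in a
listed interval.
\end{lemma}

\pf For $t\in(T-\Delta',T-\Delta]$ define $i(t)$ by
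$2K^{i(t)}<T-t\le2K^{i(t)+1}$. Call the cell of level $i(t)$ containing $t$ a
{\it top cell}. There are at most $3K$ at each level.

For a cell $v$ of level $i$ and $i_0-1\le i'<i$, define $\mathcal C(v,i')$ as
follows. It consists of the cells of level $i'$ in $v$ containing the start $t$ of
a relation that lasts until $t+K^i$ and is open at all levels strictly between
$i'$ and $i$. By Lemma \ref{starts} these cells are covered by $2^r$ intervals of
length $3K^{i'+2}$, so there are at most $K^3$ of them.

Fix a word $k$. The {\it chain} at $(t,i)$ consists of the cells containing $t$
at the levels in $(i-h_i,i]$. It is {\it blocked} if at least $h_i/(2r)$ of them
are crowded for the digits of $k$. If $k,k'$ first differ at $t$ and this chain is
blocked for neither, then $k-k'$ is open at level $i$.

We build a set $\mathcal T(k)$ of cells. Begin with the $O_{A,M_0}(1)$ top cells
at the levels $i\ge i_0$ where $T$ is not good. Then apply the following rules for
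as long as possible.
\begin{enumerate}
\item[(a)] Suppose $v$ is the lowest cell of $\mathcal T(k)$ containing $t$. If
$i'\ge i_0$, $t$ lies in a cell of $\mathcal C(v,i')$, and the chain at $(t,i')$
is blocked, attach that chain to $v$.
\item[(b)] Suppose no cell of $\mathcal T(k)$ contains $t$. If $i(t)\ge i_0$ and
the chain at $(t,i(t))$ is blocked, attach that chain to a formal root.
\end{enumerate}
Each attached chain consists of new cells, so at most $10rn/A$ cells are attached.
Every cell of level $i$ in $\mathcal T(k)$ ends at least $K^i$ before $T$.

Give each attached cell the value $\theta=K^{-r-10}$, and give a structure the
product of the values of its cells. The structures that can hang from a given cell,
or from the root, have total value at most $2$. This follows by induction on depth,
since by (\ref{summable})
$$\exp\Bigl(\sum_{i\ge i_0}K^{3+h_i}(2\theta)^{h_i}\Bigr)\le2 .$$
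So there are $O_{A,M_0}(\theta^{-10rn/A})$ possible sets $\mathcal T(k)$. As
$\log K\ll\log A$, this is $O(e^{\eta n})$ for large $A$. We classify words by
$\mathcal T(k)$.

Let two words of a class first differ at $t$, with $i(t)\ge i_0$. Some cell of
$\mathcal T$ contains $t$. For otherwise $T$ is good at level $i(t)$, their
difference is not open there, and (b) applies to one of them. Let $v$ be the lowest
such cell. No chain at $(t,i')$, with $i'\ge i_0$ below the level of $v$, is
blocked for either word, since (a) would apply to the highest one. So either $v$
has level less than $i_0$, or $t$ lies in a cell of $\mathcal C(v,i_0-1)$.

Thus $2^r$ intervals of length $\ell=3K^{i_0+1}$ suffice for each
$v\in\mathcal T$. One more covers the times with $i(t)<i_0$.\epf

\subsubsection{Words with a given support}

\begin{lemma}\label{support}
Fix $\delta>0$. Let $Q$ be a set of at most $\mu$ positions with times in
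$I=(a,b]$. The words supported on $Q$ that follow $y$ until $b+\delta|I|$ have
weight at most $e^{o(\mu)}$ as $\mu\to\infty$, uniformly in $I$, $Q$ and $y$.
\end{lemma}

\pf We first show, for every $\eta>0$ and $L\ge\max(|I|,2)$, that the words
supported on $Q$ that follow $y$ merely until $b$ satisfy
\begin{equation}\label{short}
\log({\rm weight})\ \le\ \eta|Q|+O_\eta\bigl(\exp((\log L)^{1/4})\bigr).
\end{equation}
Suppose the bound $\eta|Q|+G$ is known for intervals of length at most $D$. Cut $I$
into blocks of length $D$. At most $2|Q|/s$ blocks contain, together with their
successor, more than $s$ positions of $Q$. If two of our words first differ at a
time $t$ in any other block, except the last two, then $t+D$ is $(D,s)$-resonant.
In all remaining blocks a word is determined by its past. Writing $N$ for the
quantity (\ref{resonant}), we get the bound
$$\eta|Q|+G\bigl(2|Q|/s+O(N)\bigr)$$
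for intervals of length at most $L$.

By Lemma \ref{dense} we can start with $\eta=0$ and $G=o(D)$. Take $d$ fixed and
large, $D=2d^C\log L$, and $s/D$ a small constant depending on $d$. This gives the
bound $\eta|Q|+O_{\eta,d}(L^{3/d})$ for every $\eta>0$. Repeat with $d=\log L$,
$D=2(\log L)^{C+1}$, $s=(\log L)^{1/5}$ and $G\ll_\eta(\log L)^{1/10}$. This gives
(\ref{short}).
\medskip

Next we separate $Q$ into clusters. For a given position of $Q$, the number of
positions of $Q$ within time $\mu^{4i}$ of it can double, on passing from $i$ to
$i+1$, for at most $\log_2\mu$ values of $i$. So for some
$1\le i\le(\log\mu)^{3/2}$ it fails to double at all but $o(\mu)$ positions. Fix
the digits at those $o(\mu)$ positions, at a cost $e^{o(\mu)}$, and absorb them in
$y$.

Put $\sigma=2\mu^{4i}$. Two remaining positions are at most $\sigma$ or at least
$\mu^3\sigma$ apart. Otherwise their small neighbourhoods would be disjoint and
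contained in both large ones, and one of the counts would double. So they form
clusters $Q_1,Q_2,\dots$ of diameter at most $\sigma$, at mutual distance at least
$\mu^3\sigma$. Number them so that $|Q_1|\ge|Q_2|\ge\cdots$. Since
$\log\sigma\ll(\log\mu)^{5/2}$, the error term in (\ref{short}) is $o(\mu)$ for
$L\ll\mu^4\sigma$. In particular we may assume $\delta|I|\ge\mu^4\sigma$.

Record a word by the vectors $(\xi_j(k|_{Q_c}))_j$, one for each cluster. Let
$\mathcal L$ be the rational span of the differences of the records of our words.
Let $\mathcal L_l$ be its subspace vanishing at all clusters $c>l$. We claim that,
for each fixed $A$ and large $\mu$,
\begin{equation}\label{dimension}
\dim\mathcal L_l\ \le\ 10r2^rl/A+O_{A,\delta}(1).
\end{equation}

The dimension is at most $r$ times the number of clusters that are the earliest
nonzero cluster of some vector in $\mathcal L_l$. After scaling coordinates by
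powers of the $g_j$, records are integer vectors with entries $O(e^\sigma)$. By
Cramer's rule, each such cluster is witnessed by an integer combination of
differences with coefficients $e^{O(\mu\sigma)}$. Expand this combination in
balanced digits. We get a relation with all digits within $O(\mu\sigma)$ of
$Q_1\cup\dots\cup Q_l$. It starts near the cluster in question and lasts until
$b+\delta|I|/2$.

Choose levels $i_1,i_2$ with $K^{i_1}\asymp\mu^2\sigma$ and
$K^{i_2}\le\delta|I|/4<K^{i_2+1}$. The $O(\mu\sigma)$-neighbourhood of
$Q_1\cup\dots\cup Q_l$ meets at most $2l$ cells of level $i_1$. So it has at most
$10l/A$ crowded cells above that level. Assign each start to the lowest crowded
cell containing it with level in $(i_1,i_2)$, or to its cell of level $i_2$ if
there is none. The relation is thin at all levels strictly between $i_1$ and the
level of that cell. By Lemma \ref{starts}, at most $2^r$ clusters are assigned to
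any one cell. This proves (\ref{dimension}).

Call $c$ a {\it jump} if $\mathcal L_c\ne\mathcal L_{c-1}$. Given $\eta>0$, by
(\ref{dimension}) there is a constant $l_0$ such that at most $\eta l$ jumps are
at most $l$, for all $l\ge l_0$. By partial summation, the clusters at the jumps
beyond $l_0$ contain at most $\eta\mu$ positions. Fix their digits, at a cost
$e^{O(\eta\mu)}$. The largest index at which two records differ is a jump, so the
words can now differ only on $Q_1,\dots,Q_{l_0}$. Apply (\ref{short}) to these
clusters in order of time. The total weight is $e^{O(\eta\mu)+o(\mu)}$.\epf

\subsubsection{Letting the support vary}

Let $0<\delta\le1$. A {\it $(\delta,n)$-family} on $I=(a,b]$ is a set of words on
$(a,b+\delta|I|]$ with $s(k)\le n$ that follow a common $y$ until $b+\delta|I|$
and have distinct restrictions to $I$. Its weight is $\sum\omega(k_{\le b})$. Let
$N_\delta(n)$ be the supremum of these weights over all $I$ and all families. By
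Lemma \ref{containers} with $\eta=1$,
\begin{equation}\label{crude}
\mbox{a $(\delta,n)$-family has }O_\delta(e^{C_0n})\mbox{ members},
\end{equation}
where $C_0\ge1$ does not depend on $\delta$.

\begin{lemma}\label{subexp}
$N_\delta(n)\le e^{o(n)}$ for every fixed $\delta$.
\end{lemma}

\pf Let $\Lambda=\sup_\delta\limsup_nn^{-1}\log N_\delta(n)\le C_0$, and suppose
$\Lambda>0$.
\medskip

\noindent{\it Step 1: most digits lie in a fixed set.} We claim that for
$0<\theta<1$ there is $C(\theta)$ with the following property. For each $\delta$
and large $n$, every $(\delta,n)$-family splits into a part of weight at most
$e^{\Lambda(1-\theta/2)n}$ and at most $e^{\theta n}$ classes. Each class has a set
$P$ of at most $C(\theta)n$ positions in $I$, outside which each member has at
most $\theta n$ digits.

Take a small $\gamma$ with $1/\gamma$ integral. Then
$N_\gamma(n')\le C_\gamma e^{(\Lambda+\gamma)n'}$ for all $n'$. Apply Lemma
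\ref{containers} with $\eta$ small in terms of $\theta$ and $C_\gamma$. Cut the line
into blocks of length $\ell$. For each word, one of $1/\gamma$ offsets of the blocks
puts at most $\gamma n$ of its digits in their initial portions of length
$\gamma\ell$. Refine the classes by this offset.

Consider the $q\le2\eta n+O(1)$ blocks that meet a listed interval and end by
$b-\ell$. Let $P$ consist of their positions in $I$. Let $n_\nu$ count the digits
in the $\nu$th block and the time $\gamma\ell$ after it. Within a class, the
restrictions to the earlier of these blocks determine the word up to the start of
the $\nu$th. Given these and $n_\nu$, its possible restrictions to the $\nu$th
block have weight at most $N_\gamma(n_\nu)$. Only $O(1)$ further positions, near
$b$, are needed to determine it on $I$.

A word with more than $\theta n$ digits outside $P$ has
$\sum n_\nu\le(1-\theta+\gamma)n$. So all such words together have weight
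$$\ll\ e^{\eta n}\binom{2n+q}{q}C_\gamma^q\,e^{(\Lambda+\gamma)(1-\theta+\gamma)n}.$$
The claim follows.
\medskip

\noindent{\it Step 2: the other digits have little entropy.} Put
$\theta_1=\Lambda/(20C_0)$. Take a large integer $w$, and then a much smaller
$\theta_2>0$. For some $\delta$ and arbitrarily large $n$ there is a
$(\delta,n)$-family of weight at least $e^{\Lambda(1-\theta_2/4)n}$. Necessarily
$|I|\to\infty$. Applying Step 1 with $\theta_1$ and $\theta_2$, we find a subfamily
of weight at least $e^{3\Lambda n/4}$ with fixed sets $P_1$ and $P_2$.

Choose an integer $c\ll\log w$ with $3^{c-1}>w$. Let $P$ consist of the positions
$(j,a')$ in $I$ such that $(j,a'+i)\in P_2$ for some $0\le i<c$. Choose $k$ from the
subfamily with probability proportional to its weight. Let $Y$ be its restriction
to the positions outside $P$ with time at most $b+\delta|I|/2$. We bound the
Shannon entropy ${\bf H}(Y)$.

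Take independent copies $k_1,\dots,k_w$, with restrictions $Y_1,\dots,Y_w$. Let
$\bar k$ be the word with $\xi_j(\bar k)=\sum_\nu\xi_j(k_\nu)$ for all $j$. Adding
one digit to a balanced expansion raises the number of digits by at most one,
because a carry stops at the first zero. Hence
$$s(\bar k)\ \le\ \bar n:=c|P_1|+w\theta_1n .$$
Also $\bar k$ starts after $a-O_w(1)$ and follows $wy$ until $b+0.9\delta|I|$. By
(\ref{crude}), its restriction to the times up to $b+0.6\delta|I|$ has entropy at
most $C_0\bar n+O(1)$.

Call a digit of $Y_\nu$ at $(j,a')$ {\it hidden} if another copy has a digit at one
of $(j,a'),\dots,(j,a'+c-1)$. If it is not hidden, then $\bar k$ has a digit at one
of these positions. Indeed $\|g_j^{a'-1}\xi_j(k_\nu)\|\ge1/(2g_j)$, whereas this
quantity is at most $g_j^{-c}/2$ for a word vanishing at all of them. So, given
the restriction of $\bar k$, the positions of the digits that are not hidden have
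entropy $O_w(\theta_2\log(1/\theta_2)n)$.

For a position $x\notin P_2$, let $\pi_x$ be the probability that $k$ has a digit
there. Then $\sum\pi_x\le\theta_2n$. A hidden digit of $Y_\nu$ occurs at $x$ with
probability at most $w\pi_x\sum_{x'}\pi_{x'}$, summed over the $c$ positions just
described. An event of probability $\pi$ has entropy at most $2\sqrt\pi$. So the
hidden positions have entropy $O_w(\theta_2n)$, and so do the values of the digits.
Therefore
$$w{\bf H}(Y)\ \le\ C_0\bigl(cC(\theta_1)+w\theta_1\bigr)n
+O_w\bigl(\theta_2\log(1/\theta_2)n\bigr)+O(1).$$
With $w$ large and then $\theta_2$ small, ${\bf H}(Y)\le\Lambda n/4$.

Some value of $Y$ thus has probability at least $e^{-\Lambda n/4}$. The words giving
it have distinct restrictions to $P$, of total weight at least $e^{\Lambda n/2}$.
These restrictions follow $y+\xi(Y)$ until $b+\delta|I|/2$. Since $|P|\ll n$, this
contradicts Lemma \ref{support}.\epf

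We can now prove Proposition \ref{propb}. By Lemma \ref{subexp},
$N_1(n')\le C'e^{\eta n'/4}$ for all $n'$. Apply Lemma \ref{containers} with a
parameter $\eta'$ that is small in terms of $\eta$ and $C'$. As in Step 1, cut the
line into blocks of length $\ell$. Consider the $q\le2\eta'n+O(1)$ blocks that meet
a listed interval and end by $T-\Delta-\ell$. Let $n_\nu$ count the digits in the
$\nu$th block and its successor, so that $\sum n_\nu\le2n$. Summing over the classes
and the $n_\nu$, the restrictions of our words to the times up to $T-\Delta$ have
weight
$$\ll\ e^{\eta'n}\binom{2n+q}{q}C'^{\,q}e^{\eta n/2}\ \ll\ e^{\eta n}.$$
The continuations of each restriction have weight at most $Z_n(T,\Delta)$. This
proves Proposition \ref{propb}, and with it Theorems \ref{tech} and \ref{main}.

\end{document}
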